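\documentclass[reqno, a4paper]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{{\rm id}}
\newcommand{\Ham}{{\rm Ham}}
\newcommand{\tHam}{\widetilde{\rm Ham}}
\DeclareMathOperator{\Cal}{Cal}

\begin{document}

\title[Commutator length in the $C^1$ topology]{Commutator length and quasimorphisms of Hamiltonian diffeomorphisms in the $C^1$ topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the commutator length, the autonomous norm and every other conjugation-invariant norm on the group of smooth Hamiltonian diffeomorphisms of a closed symplectic manifold are bounded on a $C^1$-neighbourhood of the identity. We deduce that every homogeneous quasimorphism on this group, or on its universal cover, is $C^1$-continuous. We also show that $C^1$ cannot be replaced by $C^\alpha$ with $\alpha<1$.
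\end{abstract}

\maketitle

\section{Introduction and Preliminaries}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $d=2n$. By a theorem of A.~Banyaga~\cite{Ban}, the group $\Ham(M)$ of its smooth Hamiltonian diffeomorphisms is simple and the universal cover $\tHam(M)$ is perfect. So these groups have no non-zero homomorphisms to $\R$. Their place is taken by quasimorphisms, which have been constructed by means of Maslov indices, braids and Floer homology (see e.g.~\cite{BG,En,EP,GG,Sh}).

The continuity properties of a particular quasimorphism are usually read off from its construction. O.~Edtmair~\cite{Ed} showed that continuity in the $C^\infty$ topology is automatic. In this paper we determine the least order of differentiability for which automatic continuity holds.

\subsection{Conjugation-invariant norms}
The commutator length ${\rm cl}(f)$ is the least number of commutators whose product is $f$. The autonomous norm is the least number of time-one maps of time-independent Hamiltonians whose product is $f$. Both are conjugation-invariant norms on $\Ham(M)$ (see~\cite{BIP,BK}). The commutator length is unbounded on $\Ham(M)$ for every closed surface $M$~\cite{GG}.

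It was proven in~\cite[Theorem 1.1]{Ed} that on some $C^\infty$-neighbourhood of the identity ${\rm cl}$ is bounded by a constant depending only on $d$. Such a neighbourhood contains a $C^k$-neighbourhood for some $k$. However, the proof rests on the Herman--Sergeraert theorem on Diophantine rotations, which loses derivatives. As far as we know, it has been open whether one can take $k=1$, even for $M=S^2$.

We prove that one can, for every $M$ and for all conjugation-invariant norms at once (see Theorem~\ref{global} below).

\subsection{Quasimorphisms}
A real function $\varphi$ on a group is called a homogeneous quasimorphism if $\varphi(f^k)=k\varphi(f)$ for all $k\in\mathbb Z$ and its defect
$$D(\varphi):=\sup_{f,g}|\varphi(fg)-\varphi(f)-\varphi(g)|$$
is finite. Such a function is additive on commuting elements, and $|\varphi(f)|\le 2kD(\varphi)$ whenever $f$ is a product of $k$ commutators.

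For the identity component of the full diffeomorphism group, every homogeneous quasimorphism is $C^1$-continuous~\cite[Appendix]{BHW}. The reason is that it vanishes on diffeomorphisms supported in balls, and this fails for $\Ham(M)$. Continuity in the $C^0$ topology was studied in~\cite{EPP}; it is a genuine restriction on a quasimorphism. Moreover, it was pointed out in~\cite{Sh} that the quasimorphism on $\tHam(M)$ constructed there can at best be $C^1$-continuous.

We prove that every homogeneous quasimorphism on $\tHam(M)$ is $C^1$-continuous and is dominated by the $C^2$ norm of the Hamiltonian (see Theorem~\ref{qm}). Both exponents are optimal for every $M$ (see Proposition~\ref{sharp}).

\subsection{Generating functions}
All diffeomorphisms and Hamiltonians below are smooth. We write $A\lesssim A'$ if $A\le CA'$ with $C$ depending only on $d$. For a ball $B\subset\R^d$, we denote by $tB$ its concentric dilate and by $G(B)$ the group of compactly supported Hamiltonian diffeomorphisms of $B$. A \emph{copy} of a map is its conjugate by $x\mapsto x_0+\rho x$, $\rho>0$. For $\rho=1$ it is called a \emph{translate}. Set
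$$\|f\|:=\sup_x\|Df(x)-I\|,\qquad |H|_2:=\sup_x\|D^2H(x)\|.$$
Copies have the same norm, and $1+\|fg\|\le(1+\|f\|)(1+\|g\|)$. If $f$ is symplectic, then $\|f^{-1}\|=\|f\|$.

Let $\omega(u,v)=\langle Ju,v\rangle$. For $H\in C_c^\infty(\R^d)$ with $|H|_2\le1/10$ put
$$\alpha_H^\pm:=\id\pm J\nabla H,\qquad E(H):=\alpha_H^+\circ(\alpha_H^-)^{-1}.$$
The derivative of $E(H)$ at $\alpha_H^-(x)$ is the Cayley transform $(I+S)(I-S)^{-1}$ of $S=JD^2H(x)$. Hence, $f=E(H)$ is symplectic and
\begin{equation}\label{cayley}
\|D^2H(x)\|\le\|Df(\alpha_H^-x)-I\|\le3\|D^2H(x)\|.
\end{equation}
Conversely, every compactly supported symplectomorphism $f$ with small $\|f\|$ has this form, with $\alpha_H^-=((\id+f)/2)^{-1}$. The function $H$ is supported in a ball $B$ if and only if $f$ is, and then $f\in G(B)$. It follows from the definition that
\begin{equation}\label{supp}
{\rm supp}\,\big(E(H)^{-1}E(H')\big)\subset\alpha_H^-\big({\rm supp}(H'-H)\big).
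\end{equation}

The Calabi homomorphism is given by $\Cal f=\int S_f\,dx$, where $S_f$ is the compactly supported primitive of $f^*\vartheta-\vartheta$ and $\vartheta=\frac12\omega(x,dx)$. For $f=E(H)$ a direct computation gives $S_f\circ\alpha_H^-=\langle x,\nabla H\rangle-2H$. Passing to a copy multiplies $\Cal$ by $\rho^{d+2}$. Thus, if $H$ is supported in a ball of radius $r$, then
\begin{equation}\label{cal}
|\Cal f|\lesssim r^{d+1}\sup|f-\id|\lesssim r^{d+2}\|f\|,
\end{equation}
and for $r=1$ we have
\begin{equation}\label{cal2}
\Cal f=-(d+2)\int H\,dx+O(\|f\|^2).
\end{equation}
We fix an autonomous flow $\tau^t$ in $G(B(0,1))$ with $\Cal\tau^t=t$.

\subsection{Smooth perfectness}
We shall use the following special case of~\cite[Corollary 1.6]{Ed}, stated in a scale invariant form.

\begin{thm}\label{edt}
There exist integers $m$ and $j_0\ge4$ and a number $\eta>0$, depending only on $d$, with the following property. Set
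$$\|f\|_s:=\max_{1\le j\le j_0}s^{j-1}\sup\|D^j(f-\id)\|,\quad s>0.$$
If $B$ has radius $r$, $f\in G(B)$, $\Cal f=0$ and $\|f\|_r\le\eta$, then $f$ is a product of $m$ commutators in $G(2B)$.
\end{thm}

The quantity $\|f\|_s$ increases with $s$ and tends to $\|f\|$ as $s\to0$. As long as the quantities involved are small, the chain rule gives $\|f^{-1}\|_s\lesssim\|f\|_s$ and $\|fg\|_s\lesssim\|f\|_s+\|g\|_s$. It also shows that $\|E(H)\|_s$ is comparable to $\max_{2\le j\le j_0+1}s^{j-2}\sup\|D^jH\|$.

Our argument follows J.~Mather's strategy~\cite{Ma} of improving a diffeomorphism modulo commutators. In Section~2 we write a $C^1$-small map as a product of many much smaller maps and a remainder whose support has small measure. In Section~3 we translate the small factors at random, so that they almost cancel. This allows us to halve the diameter of the support at the cost of a bounded number of commutators, without creating finer oscillations. After sufficiently many steps Theorem~\ref{edt} applies. Finally, we merge the commutators used in all the steps.

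\section{Factorisation of $C^1$-small symplectomorphisms outside a set of small measure}

The remainder just mentioned will be factorised again an unbounded number of times, and we cannot afford to lose a constant in its norm each time. So we describe all successive remainders in terms of one generating function.

Let $\eps$ be small and let $H$ be supported in $B(0,1)$, with $|H|_2\le\eps$. Fix $\kappa\in C_c^\infty(B(0,1))$ with integral $1$ and vanishing moments of orders $1$ and $2$, and put $\kappa_\ell=\ell^{-d}\kappa(\cdot/\ell)$. The functions
$$\Delta_0H:=H*\kappa_1,\qquad \Delta_kH:=H*\kappa_{2^{-k}}-H*\kappa_{2^{1-k}},\quad k\ge1,$$
are supported in $B(0,2)$. Fix $\psi\in C_c^\infty(B(0,d))$ whose integer translates sum to $1$.

A \emph{site} of level $k\ge0$ is a pair $q=(k,z_q)$ with $z_q\in2^{-k}\mathbb Z^d$ and $|z_q|\le d+2$. We set
$$\ell_q:=2^{-k},\quad B_q:=\overline B(z_q,d\ell_q),\quad h_q:=\psi\Big(\frac{\cdot-z_q}{\ell_q}\Big)\Delta_kH,$$
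$$y_q:=\alpha_H^-(z_q),\quad D_q:=B(y_q,2d\ell_q),\quad \beta_q:=\max_{0\le j\le j_0+2}\ell_q^{j-2}\sup\|D^jh_q\|.$$
Thus, $H=\sum_qh_q$. Let $a_q$ be the mean of $\|D^2H\|$ over $4B_q$. For $k\ge1$ the operator $\Delta_k$ annihilates affine functions, and for $k=0$ the ball $4B_q$ contains the support of $H$. So the Poincar\'e inequality gives $\beta_q\lesssim a_q\le\eps$.

We also have the standard Carleson estimate
\begin{equation}\label{carleson}
\sum_{q:\ \ell_q\le r,\ z_q\in B(x,r)}\beta_q^2\,\ell_q^d\lesssim\eps^2r^d,\qquad x\in\R^d,\ r>0.
\end{equation}
Indeed, there are $\lesssim1$ sites of level $0$, and they occur only for $r\ge1$. For the other sites we may subtract from $H$ its first order Taylor polynomial at $x$ and cut off the result outside $B(x,5dr)$. We obtain a function $K$ with $\|D^2K\|_{L_2}^2\lesssim\eps^2r^d$. By the Sobolev inequality on the balls $B_q$, the sum is at most a constant times
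$$\sum_{k\ge1}\ \sum_{j\le j_0+2+d}2^{-k(2j-4)}\|D^j\Delta_kK\|^2_{L_2}.$$
This is $\lesssim\|D^2K\|_{L_2}^2$ by the Plancherel theorem, since $\widehat\kappa(\xi)=1+O(|\xi|^3)$.

A site $p$ is a \emph{parent} of $q$ if $\ell_p=2\ell_q$ and $B_p\cap B_q\ne\emptyset$. We write $p\preceq q$ if $p$ is obtained from $q$ by passing to a parent zero or more times. In this case $|z_p-z_q|\le3d\ell_p$ and, therefore,
\begin{equation}\label{desc}
D_q\subset3D_p.
\end{equation}
A finite set $T$ of sites is \emph{hereditary} if it contains all parents of its elements. For such a set we put $H_T:=\sum_{q\in T}h_q$ and $f_T:=E(H_T)$.

\begin{lem}\label{basic}
Let $T$ be hereditary.

{\rm(a)} We have $|H_T|_2\lesssim\max_{q\in T}a_q\le\eps$. If $\ell_q\ge s$ for all $q\in T$, then $\|f_T\|_s\lesssim\eps$.

{\rm(b)} If $q\notin T$ and $T\cup\{q\}$ is hereditary, then the maps $w^t_q:=f_T^{-1}E(H_T+th_q)$, $0\le t\le1$, are supported in $D_q$ and
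\begin{align}
\|D^j(w_q^t-\id)\|&\lesssim\beta_q\ell_q^{1-j},\quad 0\le j\le j_0,\label{w1}\\
\|D^j(w_q^t-\id-t(w_q^1-\id))\|&\lesssim\beta_q^2\ell_q^{1-j},\quad j=0,1.\label{w2}
\end{align}
\end{lem}

\begin{proof}
(a) Fix $x\in B(0,2)$ and let $q\in T$ have the greatest level $k$ among the sites with $x\in B_q$. If there is no such site, then $H_T$ vanishes near $x$. Since $T$ is hereditary, it contains every site $p$ of level less than $k$ with $x\in B_p$. Hence, near $x$ the function $H_T$ is the sum of $H*\kappa_{2^{1-k}}$ (absent if $k=0$) and $\lesssim1$ functions $h_p$, $p\in T$. The Hessian of the first term at $x$ is $\lesssim a_q$, and the first assertion follows. The second one follows by summing the bounds $\|D^jh_p\|\lesssim\eps\ell_p^{2-j}$, $j\ge3$, over the levels.

(b) Let $x\in B_q\cap B(0,2)$. Among the sites $p$ with $x\in B_p$, the set $T$ contains all those of lower level than $q$. It contains none of higher level, since $q\notin T$. Thus, on $B_q$ we have
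$$|\nabla H_T-\nabla H|\lesssim\eps\ell_q,\qquad\|D^jH_T\|\lesssim\eps\ell_q^{2-j},\quad 2\le j\le j_0+2.$$
The first estimate and~\eqref{supp} give the assertion about supports. Rescale so that $\ell_q=1$ and put $K_t=H_T+th_q$. The isotopy $(w^t_q)^{-1}=E(-K_t)f_T$ is generated by the vector field $X_t$ given by
$$X_t\circ\alpha_{K_t}^-=-2(I+JD^2K_t)^{-1}J\nabla h_q.$$
Hence, $\|X_t\|_{C^{j_0}}\lesssim\beta_q$ and $\|\partial_tX_t\|_{C^1}\lesssim\beta_q^2$. This gives~\eqref{w1} and shows that $w_q^t=\id-tX_0+O(\beta_q^2)$ in $C^1$, which implies~\eqref{w2}.
\end{proof}

\begin{dfn}
An $(\eps,s)$-block is a map $F=f_{T_0}^{-1}f_{T_1}$, given together with $H$ and hereditary sets $T_0\subset T_1$ such that $\ell_q\ge s$ on $T_1$. We also allow copies, with all lengths and balls rescaled accordingly. The sites of $F$ are the elements of $T_1\setminus T_0$, and its shadow is the union of their balls $D_q$. A subblock of $F$ is a block $f_{S_0}^{-1}f_{S_1}$ with $T_0\subset S_0\subset S_1\subset T_1$.

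A layer is a finite product of blocks $F_j$, given together with balls $B_j$ containing their shadows, such that the balls $4B_j$ are pairwise disjoint. Its volume is $\sum_j|B_j|$.
\end{dfn}

By Lemma~\ref{basic}, a block is supported in its shadow, and a layer $W$ of $(\eps,s)$-blocks satisfies $\|W\|_s\lesssim\eps$. A subblock of an $(\eps,s)$-block is an $(\eps,s)$-block with the same $\eps$ and $s$.

The following lemma is a Whitney decomposition for blocks.

\begin{lem}\label{split}
A block $F$ with shadow $\Sigma$ is a product of $\lesssim1$ layers of its subblocks, of total volume $\lesssim|\Sigma|$. All the corresponding balls $4B_j$ lie in $\Omega:=\bigcup_q1000D_q$, where $q$ runs over the sites of $F$.
\end{lem}

\begin{proof}
By the Vitali covering lemma, $|\Omega|\lesssim|\Sigma|$. Put $\rho(y)={\rm dist}(y,\R^d\setminus\Omega)/100$. Among the points $y_q$ choose a maximal family $\{c_j\}$ for which the balls $B(c_j,\rho_j)$, $\rho_j=\rho(c_j)$, are disjoint. Then every $y_q$ lies in some $B(c_j,3\rho_j)$. Let $B_j=B(c_j,4\rho_j)$. We have $4B_j\subset\Omega$ and $\sum|B_j|\lesssim|\Sigma|$. If two of the balls $4B_j$ meet, then their radii differ by a factor of at most $2$. So each of them meets $\lesssim1$ others, and we can colour them with $\lesssim1$ colours so that balls of one colour are disjoint. We enumerate them colour by colour.

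Let $S_0=T_0$. To obtain $S_j$ from $S_{j-1}$, add all sites $p$ of $F$ such that $p\preceq q$ for some site $q$ of $F$ with $y_q\in B(c_j,3\rho_j)$. The sets $S_j$ are hereditary and the last one is $T_1$. For such $p$ and $q$, the inclusions $y_q\in3D_p$ and $1000D_p\subset\Omega$ show that the radius of $D_p$ is at most $103\rho_j/997$. Hence, $D_p\subset B_j$. The factorisation $F=\prod_jf_{S_{j-1}}^{-1}f_{S_j}$ is the required one.
\end{proof}

Factorisations of bi-Lipschitz maps outside a set of small measure were obtained in~\cite{DRS} by means of a corona decomposition. We need symplectic factors, and we need the sum of their norms to stay bounded. Our proof is also a stopping time argument.

\begin{prop}\label{roots}
Let $N\in\mathbb N$ and let $\eps$ be sufficiently small in terms of $N$. Every $(\eps,s)$-block $F$ with shadow in a ball $B$ can be written as
$$F=A_N\cdots A_1F',$$
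where $A_i\in G(B)$, $\|A_i\|\lesssim\eps/N$, $\|A_i\|_s\lesssim\eps$, and $F'$ is a subblock of $F$ whose shadow has measure $\lesssim N^{d+3}\eps|B|$.
\end{prop}

\begin{proof}
By scale invariance, we may assume that $F=f_{T_0}^{-1}f_{T_1}$. We go through the sites of $F$ in order of increasing level, updating a hereditary set $T$ and maps $V^t$, $t\in\{0,\frac1N,\dots,1\}$. Initially, $T=T_0$ and $V^t=\id$. Put
$$u^t:=V^t-\id-t(V^1-\id)$$
and let $|Du^t|$ denote the Hilbert--Schmidt norm. A site $q$ is \emph{skipped} if one of its parents is not in $T$. Otherwise, it is \emph{rejected} if $|Du^t(y)|>\eps/N$ for some $t$ and some $y\in D_q$. In the remaining case it is \emph{accepted}: we replace $V^t$ by $V^tw_q^t$ and $T$ by $T\cup\{q\}$. At all times $V^0=\id$ and $V^1=f_{T_0}^{-1}f_T$.

\emph{Step 1: pointwise estimates.} We claim that at all times
\begin{equation}\label{small}
\sup|Du^t|\le2\eps/N.
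\end{equation}
Suppose that this holds up to the moment when a site $q$ of level $k$ is examined. Since $\|V^1\|\lesssim\eps$, all the maps $V^t$ obtained so far satisfy $\|V^t\|\lesssim\eps$. Let
$$b_j:=\sum_p\beta_p\,\chi_{2D_p}\lesssim\eps,$$
where the sum is taken over the sites of $F$ of level $j$.

Write $V^t=w_1\cdots w_r$, with the finest factors on the right, and follow a point $y$ through this composition. A factor of level $j$ moves points by $\lesssim\eps2^{-j}$, and $y$ lies in $\lesssim1$ balls $2D_p$ of each level. By induction along the trajectory, the factors of levels at least $j$ move $y$ by $\lesssim\eps2^{-j}$ in total, and only factors $w_p^t$ with $y\in2D_p$ act on it. The derivatives of $w_1\cdots w_i$ and of $w_{i+1}\cdots w_r=(w_1\cdots w_i)^{-1}V^t$ are bounded by $2$. So the chain rule and~\eqref{w1} give
\begin{equation}\label{second}
\|D^2V^t(y)\|\lesssim\sum_{j\le k}2^jb_j(y)\lesssim\eps/\ell_q.
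\end{equation}

If $q$ is accepted, then $u^t$ changes by
$$v=\big(w_q^t-\id-t(w_q^1-\id)\big)+(Z^t\circ w_q^t-Z^t)-t(Z^1\circ w_q^1-Z^1),$$
where $Z^t=V^t-\id$. This function is supported in $D_q$. By~\eqref{w1}, \eqref{w2} and~\eqref{second},
\begin{equation}\label{incr}
|v|\lesssim\eps\beta_q\ell_q,\qquad|Dv|\lesssim\eps\beta_q\lesssim\eps^2.
\end{equation}
Before the change we had $|Du^t|\le\eps/N$ on $D_q$. Hence, \eqref{small} persists.

\emph{Step 2: an energy estimate.} Integrating by parts and using~\eqref{second} and~\eqref{incr}, we see that the acceptance of $q$ increases $\int|Du^t|^2$ by
$$-2\int\langle\Delta u^t,v\rangle+\int|Dv|^2\lesssim\eps\int_{D_q}\beta_q\sum_{j\le k}2^{j-k}b_j.$$
We sum over $q$ and apply the Cauchy--Schwarz inequality and~\eqref{carleson}. It follows that the final functions $u^t$ satisfy
\begin{equation}\label{energy}
\int|Du^t|^2\lesssim\eps\sum_{j\le k}2^{j-k}\int b_jb_k\lesssim\eps\sum_k\int b_k^2\lesssim\eps\sum_q\beta_q^2\ell_q^d\lesssim\eps^3|B|.
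\end{equation}

\emph{Step 3: the remainder.} Let $q$ be rejected because of $t$ and $y$. By~\eqref{second}, at that moment the mean of $Du^t$ over $B'_q:=B(y,c\ell_q/N)\subset3D_q$ has norm at least $\eps/(2N)$, for a small constant $c=c(d)$. By~\eqref{incr}, all later changes of $u^t$ add up to a function bounded by $C\eps^2\ell_q$. By the divergence theorem, they change this mean by $\lesssim N\eps^2$. Hence, for the final $u^t$ we have
$$\int_{B'_q}|Du^t|^2\ge\Big(\frac{\eps}{4N}\Big)^2|B'_q|\gtrsim\frac{\eps^2}{N^{d+2}}|3D_q|.$$
We apply the Vitali covering lemma and sum~\eqref{energy} over $t$. It follows that the union of the balls $3D_q$ over the rejected sites has measure $\lesssim N^{d+3}\eps|B|$. Every site $p$ of $F':=f_T^{-1}f_{T_1}$ satisfies $q\preceq p$ for some rejected $q$. By~\eqref{desc}, the shadow of $F'$ lies in this union.

\emph{Step 4: the factors.} Put $A_i=V^{i/N}(V^{(i-1)/N})^{-1}$. Then $F=A_N\cdots A_1F'$. By~\eqref{small}, we have $\|DV^{i/N}(y)-DV^{(i-1)/N}(y)\|\lesssim\eps/N$ for all $y$, so $\|A_i\|\lesssim\eps/N$.

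Finally, let $V_k$ be the map $V^t$ after level $k$ has been processed. Then $V_k=V_{k-1}W_k$, where $\|W_k\|_{2^{-k}}\lesssim\eps$, since locally $W_k$ has $\lesssim1$ factors. By the chain rule, the numbers $e_k=\max_{2\le j\le j_0}2^{-k(j-1)}\sup\|D^jV_k\|$ satisfy
$$e_k\le\tfrac12(1+C\eps)e_{k-1}+C\eps.$$
Hence, $e_k\lesssim\eps$. Only levels with $2^{-k}\ge s$ occur, so $\|V^t\|_s\lesssim\eps$ and $\|A_i\|_s\lesssim\eps$.
\end{proof}

\section{Commutator length of $C^1$-small Hamiltonian diffeomorphisms of a ball}

We begin with five auxiliary lemmas. The first one shows that independent random translates almost cancel.

\begin{lem}\label{random}
Let $L\ge1$ and let $b\le L^{-d-3}$ be small. Let $A_1,\dots,A_N\in G(B(0,1))$ satisfy $\Cal A_i=0$ and $\|A_i\|\le b/N$. There exists a product $P$ of translates of $A_1,\dots,A_N$ by vectors from $B(0,L)$ such that $\|P\|\le2b$ and
$$\big|\{x:\ \|DP(x)-I\|>CbL^{-d-3}\}\big|\lesssim L^{3d+6}/N,$$
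where $C$ depends only on $d$.
\end{lem}

\begin{proof}
Fix a smooth probability density $p$ supported in $B(0,1)$ and choose the vectors $v_i$ independently with density $p_L=L^{-d}p(\cdot/L)$. Put $a=b/N$ and write $A_i=E(H_i)$. Then $A_i-\id=2J\nabla H_i+O(a^2)$, and $\int H_i=O(a^2)$ by~\eqref{cal2}. Therefore, for every $x$,
\begin{align*}
\mathbb E\big(DA_i(x-v_i)-I\big)&=D\big((A_i-\id)*p_L\big)(x)\\
&=2J(H_i*D^2p_L)(x)+O(a^2)=O(aL^{-d-3}).
\end{align*}

Fix $x$. We have $DP(x)=(I+\xi_N)\cdots(I+\xi_1)$, where $\xi_i=DA_i(x_{i-1}-v_i)-I$ and the point $x_{i-1}$ depends only on $v_1,\dots,v_{i-1}$. Since $\|\xi_i\|\le a$, we obtain $\|P\|\le2b$ and $DP(x)-I=\sum\xi_i+O(b^2)$. The conditional means of the $\xi_i$ add up to $O(bL^{-d-3})$. The rest is a sum of martingale differences, of second moment $\lesssim b^2/N$. By Chebyshev's inequality, $x$ lies in the set in question with probability $\lesssim L^{2d+6}/N$. It remains to integrate over $B(0,L+1)$.
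\end{proof}

In the next two lemmas $P=E(H)$ is supported in a ball $B$, and sites are defined by rescaling $B$ to the unit ball.

\begin{lem}\label{cut}
Let $\Lambda\ge1$, let the radius of $B$ be at least $\Lambda s$, and let $\|P\|_s\le a$, where $a$ is sufficiently small in terms of $\Lambda$. Let $T$ be the set of all sites with $\ell_q\ge s$. Then $P=f_T\,c\,e$, where $c$ is a product of $\lesssim1$ commutators in $G(10B)$, $e\in G(10B)$ and $\|e\|_s\lesssim a/\Lambda$.
\end{lem}

\begin{proof}
We have $H_T=H*\kappa_\ell$ with $s\le\ell<2s$. So $K=H-H_T$ is supported in $2B$ and $\|D^jK\|\lesssim as^{2-j}$ for $0\le j\le j_0+1$. Take a standard partition of unity $\{\chi_i\}$ on $2B$ subordinate to balls $B(z_i,\Lambda s/2)$ centred on a lattice. Colour it with $\lesssim1$ colours so that centres of one colour are $10\Lambda s$ apart, and enumerate it colour by colour. Put
$$K_i=H_T+(\chi_1+\dots+\chi_i)K,\qquad g_i=E(K_{i-1})^{-1}E(K_i).$$
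Then $P=f_T\prod_ig_i$, $\|g_i\|_s\lesssim a$ and $\sup|g_i-\id|\lesssim as$. By~\eqref{supp}, the map $g_i$ is supported in $U_i=B(\alpha^-_H(z_i),\Lambda s)$. The balls $2U_i$ of one colour are disjoint and lie in $10B$.

Let $e_i\in G(U_i)$ be the copy of $\tau^{t_i}$ with the same Calabi invariant as $g_i$. By~\eqref{cal}, we have $|t_i|\lesssim a/\Lambda$, and so $\|e_i\|_s\le\|e_i\|_{\Lambda s}\lesssim a/\Lambda$. Since $\|g_ie_i^{-1}\|_{\Lambda s}\lesssim\Lambda^{j_0}a$, Theorem~\ref{edt} expresses $g_ie_i^{-1}$ as a product of $m$ commutators in $G(2U_i)$. By disjointness, the product of these maps over one colour is also a product of $m$ commutators. We take $e=\prod_ie_i$.
\end{proof}

The following lemma is a Calder\'on--Zygmund decomposition.

\begin{lem}\label{cz}
Let $|H|_2\le\eps$, $0<\lambda\le\eps$ and $\mu=|\{\|DP-I\|>\lambda\}|$. Let $T$ be hereditary, with $\ell_q\ge s$ on $T$. Then $f_T=P'F$, where $P'\in G(2B)$, $\|P'\|\lesssim\lambda$, $\|P'\|_s\lesssim\eps$, and $F$ is an $(\eps,s)$-block whose shadow has measure $\lesssim\mu\eps/\lambda$.
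\end{lem}

\begin{proof}
Call a site $p\in T$ bad if $a_p>2\lambda$. By~\eqref{cayley}, the set $\{\|D^2H\|>\lambda\}$ has measure $\lesssim\mu$. If $p$ is bad, then this set has density at least $\lambda/\eps$ in $4B_p$. By the Vitali covering lemma, the union of the balls $3D_p\subset\alpha_H^-(8B_p)$ over the bad sites has measure $\lesssim\mu\eps/\lambda$. Let $T_0$ consist of those $q\in T$ for which no $p\preceq q$ is bad. By Lemma~\ref{basic}(a) and~\eqref{desc}, we may take $P'=f_{T_0}$ and $F=f_{T_0}^{-1}f_T$.
\end{proof}

\begin{lem}\label{shrink}
Let $s\le r\le\rho/4$ and $g\in G(B(0,\rho))$, with $\|g\|_s$ sufficiently small in terms of $\rho/r$. There exists $g'\in G(B(0,r))$ such that $g'g^{-1}$ is a product of $\lesssim(\rho/r)^d$ commutators in $G(B(0,2\rho))$ and
$$\|g'\|\lesssim(\rho/r)^{d+2}\|g\|,\qquad\|g'\|_s\le C(d,\rho/r)\|g\|_s.$$
\end{lem}

\begin{proof}
Let $g=E(H)$. Take a standard partition of unity $\{\chi_i\}$ on $B(0,\rho)$ subordinate to $\lesssim(\rho/r)^d$ balls of radius $r/2$. The functions $H_i=(\chi_1+\dots+\chi_i)H$ satisfy $|H_i|_2\lesssim(\rho/r)^2\|g\|$. By~\eqref{supp}, every factor of $g=\prod_iE(H_{i-1})^{-1}E(H_i)$ is supported in a ball of radius $r$. We replace each factor by its translate supported in $B(0,r)$. This is a conjugation in $G(B(0,2\rho))$, so it costs one commutator.
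\end{proof}

\begin{lem}\label{pack}
Let $Q\subset B(0,1)$ be a cube of side $\sigma$. There exists $\delta=\delta(d,\sigma)>0$ with the following property. Every layer of volume at most $\delta$ whose balls lie in $B(0,\rho)$ is conjugate in $G(B(0,\rho+10))$ to a layer of translates of the same blocks for which all the balls $4B_j$ lie in $Q$.
\end{lem}

\begin{proof}
It is sufficient to move the balls into a translate $Q'$ of $Q$ lying just outside $B(0,\rho+1)$, since $Q'$ can then be translated onto $Q$. Assign to every ball $B_j$ of radius in $(2^{-i-1},2^{-i}]$ a cubical cell of side $2^{3-i}$. Arrange the cells in $Q'$ in slabs parallel to one face, with one size of cells in each slab and the smallest cells first. The total thickness of the slabs is $\lesssim\delta\sigma^{1-d}+\delta^{1/d}$, which is less than $\sigma$ for small $\delta$.

Move the balls one at a time in this order, by parallel translation along a path. The balls which have not yet been moved have radius greater than half that of the moving one. So its centre only has to avoid their closed triples. These are disjoint closed balls and do not disconnect the space. The ball then enters $Q'$ through the opposite face and slides into its cell along an empty corridor. Each move is generated by a Hamiltonian which is affine on the moving ball and is cut off in a small neighbourhood of it.
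\end{proof}

Now we can describe the inductive step. For given $\eps$ and $L$ we put $\lambda:=\eps L^{-d-3}$.

\begin{dfn}
An $s$-configuration is a map $f=We$ with $\Cal f=0$, where $W$ is a layer of $(\eps,s)$-blocks whose balls lie in $B(0,1)$, $e\in G(B(0,1))$ and $\|e\|_s\le\lambda$.
\end{dfn}

\begin{prop}\label{step}
There exist $L$, $s_0$ and $C_0$, depending only on $d$, such that the following holds for all sufficiently small $\eps$ and all $s\le s_0$. For every $s$-configuration $f$ there exists a $2s$-configuration $f'$ such that $f$ and the map $x\mapsto\frac12f'(2x)$ differ by a product of $C_0$ commutators in $G(B(0,C_0))$.
\end{prop}

\begin{proof}
Put $r=1/(100d)$. We shall choose large numbers $R$, $L$, $N$ and $\Lambda$, in this order and depending only on $d$, with $N$ a multiple of $R$. Then we set $s_0=r/\Lambda$ and take $\eps$ small in terms of all of them. The constants implied by $\lesssim$ do not depend on $L$, $N$ or $\Lambda$. We write $f\sim g$ if $fg^{-1}$ is a product of $C$ commutators in $G(B(0,C))$, with $C=C(d,L,N)$. In particular, we may permute and translate a bounded number of factors.

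\emph{Step 1.} Apply Proposition~\ref{roots} to every block of $W$, and Lemma~\ref{split} to every remainder. For small $\eps$, the set $\Omega$ arising from the block with ball $B_j$ lies in $2B_j$. These balls are disjoint, so we may multiply the factorisations. We obtain
$$W=A_N\cdots A_1\,Y_0,\qquad A_i\in G(B(0,1)),\quad\|A_i\|\lesssim\eps/N,\quad\|A_i\|_s\lesssim\eps,$$
where $Y_0$ is a product of $\lesssim1$ layers of $(\eps,s)$-blocks of total volume $\lesssim N^{d+3}\eps$. Let $t=\Cal(A_N\cdots A_1)$. Since $\Cal f=0$, it follows from~\eqref{cal} that
$$|t|\lesssim N^{d+3}\eps^2+\lambda\lesssim\lambda.$$
The maps $A_i'=A_i\tau^{-\Cal A_i}$ have zero Calabi invariant and satisfy the same bounds as $A_i$. We have $f\sim\tau^te\,A'_N\cdots A_1'\,Y_0$.

\emph{Step 2.} Divide the maps $A'_i$ into $R$ groups of equal size. Apply Lemma~\ref{random} to each group, with $b$ a constant multiple of $\eps/R$. For sufficiently large $R=R(d)$, we obtain maps $P_1,\dots,P_R\in G(B(0,L+1))$ such that $A'_N\cdots A'_1\sim P_1\cdots P_R$ and
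$$\|P_l\|\le\eps,\qquad\|P_l\|_s\le C(d,N)\eps,\qquad|\{\|DP_l-I\|>\lambda\}|\lesssim L^{3d+6}/N.$$
By~\eqref{cayley}, the generating function of $P_l$ has Hessian bounded by $\eps$. Applying Lemmas~\ref{cut}, \ref{cz} and~\ref{split} in turn, we obtain $P_l\sim P_l'e_lY_l$. Here $\|P'_l\|\lesssim\lambda$, $\|P_l'\|_s\lesssim\eps$, and $Y_l$ is a product of $\lesssim1$ layers of $(\eps,s)$-blocks of total volume $\lesssim L^{4d+9}/N$. If $\Lambda$ is large in terms of $L$ and $N$, then $\|e_l\|_s\le\lambda$.

\emph{Step 3.} We now have $f\sim g\,Y_0Y_1\cdots Y_R$, where $g=\tau^te\prod_lP'_le_l$. The map $g$ is supported in $B(0,20L)$ and satisfies $\|g\|\lesssim\lambda$ and $\|g\|_s\lesssim\eps$. By Lemma~\ref{shrink}, $g\sim g'$ for some $g'\in G(B(0,r))$ with
$$\|g'\|\lesssim L^{d+2}\lambda=\eps/L,\qquad\|g'\|_s\le C(d,L)\eps.$$
We choose $L$ so that $\|g'\|\le\eps$. For large $\Lambda$, Lemma~\ref{cut} gives $g'\sim F_0e'$, where $F_0$ is an $(\eps,s)$-block, $e'\in G(B(0,10r))$ and $\|e'\|_s\le\lambda$. The shadow of $F_0$ lies in $B(0,5dr)=B(0,1/20)$.

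\emph{Step 4.} The number of layers in $Y_0\cdots Y_R$ is bounded in terms of $d$. Choose as many disjoint cubes of side $\sigma(d)$ in $B(0,1/2)\setminus B(0,1/5)$. For large $N$ and small $\eps$, every layer has volume less than the number $\delta$ of Lemma~\ref{pack}. So we can move each layer into its own cube. Together with $F_0$, they form a single layer $W'$ of $(\eps,s)$-blocks in $B(0,1/2)$, and $f\sim W'e'$. In particular, $\Cal(W'e')=0$. The copy of $W'e'$ enlarged by the factor $2$ is a $2s$-configuration.
\end{proof}

The next lemma merges the commutators which come from different steps. It is a variant of the displacement technique of~\cite{BIP}.

\begin{lem}\label{merge}
Let $U_k=B(0,2^{-k}\rho)$ and $F_k\in G(U_k)$, $0\le k\le K$, with $F_K=\id$. Suppose that every $F_kF_{k+1}^{-1}$ is a product of $c$ commutators in $G(U_k)$. Then $F_0$ is a product of $c+1$ commutators in $G(20U_0)$.
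\end{lem}

\begin{proof}
Fix a vector $p$ of length $10\rho$ and put $p_k=2^{-k}p$. Denote by $F^{(k)}$ the translate of a map $F$ by $p_k$. Let
$$X=\prod_{k\ge0}F_k^{(k)},\qquad X'=\prod_{k\ge1}F_k^{(k)},\qquad Y=\prod_{k\ge0}F_{k+1}^{(k)}.$$
Since the balls $U_k+p_k$ are disjoint, $XY^{-1}$ is a product of $c$ commutators. Slide the balls $U_{k+1}+p_k$ to $U_{k+1}+p_{k+1}$ along straight segments, in order of decreasing $k$. They do not collide, so $Y$ is conjugate to $X'$. Hence, $F_0^{(0)}=(XY^{-1})(YX'^{-1})$ is a product of $c+1$ commutators, and so is its conjugate $F_0$.
\end{proof}

The following theorem removes all derivatives of order greater than one from the hypothesis of Theorem~\ref{edt}.

\begin{thm}\label{local}
There exist $m_1$ and $\eps_1>0$, depending only on $d$, such that for every ball $B\subset\R^d$ every $f\in G(B)$ with $\Cal f=0$ and $\|f\|\le\eps_1$ is a product of $m_1$ commutators in $G(2B)$.
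\end{thm}

\begin{proof}
We keep the constants from the proof of Proposition~\ref{step}. If $s>s_0$, then an $s$-configuration $g$ satisfies $\|g\|_1\lesssim s_0^{-j_0}\eps$. We fix $\eps=\eps(d)$ so small that Theorem~\ref{edt} applies to all such $g$.

First, let $f\in G(B(0,r))$, $\Cal f=0$ and $\|f\|<\eps$. Choose $s\le s_0$ with $\|f\|_s\le\eps$. As in Step 3 above, Lemma~\ref{cut} shows that $f$ differs from an $s$-configuration $f_0$ by $\lesssim1$ commutators in $G(B(0,1))$. Proposition~\ref{step} gives $2^ks$-configurations $f_k$, $k=1,2,\dots$, and we stop as soon as $2^ks>s_0$. The last of them is a product of $m$ commutators in $G(B(0,2))$. We apply Lemma~\ref{merge} to the maps $F_k(x)=2^{-k}f_k(2^kx)$, followed by the identity. It follows that $f$ is a product of $C$ commutators in $G(B(0,Cr))$, where $C$ depends only on $d$ and not on $s$.

By rescaling, the same holds for every ball in place of $B(0,r)$. Now let $f$ be as in the statement. By Lemma~\ref{shrink}, applied with a small $s$, it differs by $\lesssim1$ commutators in $G(2B)$ from a map $f'\in G((4C)^{-1}B)$ with $\|f'\|\lesssim\eps_1$. For small $\eps_1$ the first part of the proof applies to $f'$.
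\end{proof}

\section{Conjugation-invariant norms and quasimorphisms on closed manifolds}

Fix a Weinstein neighbourhood of the diagonal in $M\times M$. For a $C^2$-small function $H$ on $M$, let $\Psi(H)\in\Ham(M)$ be the map whose graph corresponds to $dH$. By Ono's theorem~\cite{Ono}, the flux group of $M$ is discrete. Consequently (see~\cite[Chapter 10]{MS}), the sets
$$\mathcal U_\delta:=\Big\{\Psi(H):\ \|H\|_{C^2}<\delta,\ \int_MH\omega^n=0\Big\}$$
form a base of $C^1$-neighbourhoods of the identity in $\Ham(M)$. The classes of the paths $\Psi(tH)$, $0\le t\le1$, form sets $\widetilde{\mathcal U}_\delta\subset\tHam(M)$, whose translates define the $C^1$ topology on the universal cover.

\begin{thm}\label{global}
There exists $m_2$, depending only on $d$, such that every closed connected symplectic manifold $M$ of dimension $d$ has a $C^1$-neighbourhood $\mathcal U$ of the identity in $\Ham(M)$ with the following properties.

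{\rm(a)} Every $f\in\mathcal U$ is a product of $m_2$ commutators in $\Ham(M)$.

{\rm(b)} Every $f\in\mathcal U$ is a product of $m_2$ autonomous Hamiltonian diffeomorphisms.

{\rm(c)} Every conjugation-invariant norm on $\Ham(M)$ is bounded on $\mathcal U$.
\end{thm}

\begin{proof}
Take a fine maximal separated subset of $M$ for a compatible Riemannian metric, and almost isometric Darboux charts at its points. We obtain a finite cover of $M$ by Darboux balls $U_i$, coloured with $\lesssim1$ colours so that the balls $10U_i$ of one colour are disjoint. Enumerate them colour by colour and take a subordinate partition of unity $\{\chi_i\}$. For $f=\Psi(H)\in\mathcal U_\delta$, put $H_i=(\chi_1+\dots+\chi_i)H$ and
\begin{equation}\label{frag}
g_i(t)=\Psi(tH_{i-1})^{-1}\Psi(tH_i),\qquad\text{so that}\quad\Psi(tH)=\prod_ig_i(t).
\end{equation}
For small $\delta$, we have $g_i(t)\in G(U_i)$, and $\|g_i(t)\|$ is as small as we wish. Let $e_i\in G(U_i)$ be the copy of $\tau^{t_i}$ with the same Calabi invariant as $g_i(1)$. By Theorem~\ref{local}, $g_i(1)e_i^{-1}$ is a product of $m_1$ commutators in $G(2U_i)$. Hence, $f$ is a product of $\lesssim1$ maps $c\,e$, one for each colour. Here $c$ is a product of $m_1$ commutators of Hamiltonian diffeomorphisms supported in the union $U$ of the balls $2U_i$ of that colour. The map $e$ is autonomous and tends to the identity in $C^\infty$ as $\delta\to0$. Together with~\cite[Theorem 1.1]{Ed}, this proves (a).

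Choose an autonomous $h$ with $h(U)\cap U=\emptyset$. If $a$ and $b$ are supported in $U$, then $[a,b]=[[a,h],b]$ is a product of four conjugates of $h^{\pm1}$. This proves (b). It also shows that $\nu(c)\le4m_1\nu(h)$ for every conjugation-invariant norm $\nu$.

It remains to bound $\nu(e)$. In the $C^\infty$ topology $\Ham(M)$ is a Polish group. Since it is simple, it is the union over $k$ of the analytic sets of products of at most $k$ conjugates of $h^{\pm1}$. By the theorems of Baire and Pettis~\cite[Theorem 9.9]{Ke}, one of these sets is a neighbourhood of the identity. For small $\delta$ it contains $e$, and (c) follows.
\end{proof}

A subset of $\Ham(M)$ which is relatively compact in ${\rm Diff}^1(M)$ is covered by finitely many translates of $\mathcal U$. So we have the following corollary.

\begin{cor}
Every conjugation-invariant norm on $\Ham(M)$ is bounded on every subset which is relatively compact in ${\rm Diff}^1(M)$.
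\end{cor}

The following theorem strengthens~\cite[Corollary 1.4]{Ed}. It applies, in particular, to quasimorphisms on $\Ham(M)$ itself. The passage from local boundedness to continuity is an argument of Shtern (see~\cite{EPP,Sht}).

\begin{thm}\label{qm}
Every homogeneous quasimorphism $\varphi$ on $\tHam(M)$ is continuous in the $C^1$ topology. Moreover, if $\tilde f$ is generated by a Hamiltonian $H_t$, $0\le t\le1$, then
\begin{equation}\label{lip}
|\varphi(\tilde f)|\le C(M)\,D(\varphi)\int_0^1\|H_t\|_{C^2}\,dt.
\end{equation}
\end{thm}

\begin{proof}
First, we show that $\varphi$ vanishes on every loop $\gamma$ in $G(B)$, where $B$ is a Darboux ball. Such a loop has zero Calabi invariant. By~\cite{Ban}, it is a product of some number $k$ of commutators in the universal cover of $G(B)$. Every smaller copy of $\gamma$ in $B$ is homotopic to $\gamma$. So $\gamma^K$ is represented by a product of $K$ copies supported in disjoint balls, which is again a product of $k$ commutators. Hence, $K|\varphi(\gamma)|\le2kD(\varphi)$ for all $K$, and $\varphi(\gamma)=0$.

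Now we lift the factorisation from the proof of Theorem~\ref{global}, using the paths~\eqref{frag}. The lift of each $c$ is a product of $m_1$ commutators and of loops in the groups $G(2U_i)$. The loops are central, so they do not affect $\varphi$. The lifts of the maps $e$ are $C^\infty$-close to the identity. Their commutator length is bounded, by the theorems of Baire and Pettis applied to the perfect Polish group $\tHam(M)$. Thus, for some $\delta$ and $C$ depending only on $M$, we have
$$|\varphi|\le CD(\varphi)\quad\text{on }\widetilde{\mathcal U}_\delta.$$
Since $\mathcal U_\delta$ is convex in the chart $\Psi$, every path from the identity which stays in $\mathcal U_\delta$ represents an element of $\widetilde{\mathcal U}_\delta$.

Let $\tilde f$ be represented by a path $f_t$, let $K\in\mathbb N$, and let $\tilde g$ be represented by $g_t=f_t\Psi(tH)$. If $\|H\|_{C^2}$ is small enough, then the path $f_t^{-K}g_t^K$ stays in $\mathcal U_\delta$. Hence,
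$$K|\varphi(\tilde g)-\varphi(\tilde f)|\le(C+1)D(\varphi).$$
Since $K$ is arbitrary, $\varphi$ is continuous at $\tilde f$.

Finally, cut the isotopy representing $\tilde f^K$ into pieces on which the integral of $\|H_t\|_{C^2}$ is small. By Gr\"onwall's inequality, $\tilde f^K$ is a product of at most $1+C'K\int_0^1\|H_t\|_{C^2}\,dt$ elements of $\widetilde{\mathcal U}_\delta$, where $C'=C'(M)$. Applying $\varphi$, dividing by $K$ and letting $K\to\infty$, we obtain~\eqref{lip}.
\end{proof}

Our last result shows that the regularity in Theorems~\ref{global} and~\ref{qm} cannot be lowered.

\begin{prop}\label{sharp}
For every $M$ there exist a homogeneous quasimorphism $\varphi$ on $\tHam(M)$ and Hamiltonian isotopies $\tilde g_k$ with the following properties. For every $\alpha<1$, the isotopies tend to the identity in $C^\alpha$ and their Hamiltonians tend to zero in $C^{1,\alpha}$, but $\varphi(\tilde g_k)$ has a non-zero limit. If $M$ is a surface, then ${\rm cl}$ is unbounded on every $C^\alpha$-neighbourhood of the identity in $\Ham(M)$.
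\end{prop}

\begin{proof}
Let $\varphi$ be Shelukhin's quasimorphism~\cite{Sh}. Its restriction to a Darboux ball equals $a\mathcal M+b\Cal$ with $a\ne0$, where $\mathcal M$ is the non-zero Barge--Ghys quasimorphism~\cite{BG}. The number $\mathcal M(g)$ is the integral of the asymptotic Maslov index of the derivative along the orbits of $g$. So passing to a copy at scale $\rho$ multiplies it by $\rho^d$.

Take an isotopy supported in a cube inside this ball, whose endpoint $g$ satisfies $\mathcal M(g)\neq0$. Divide the cube into $k^d$ equal cubes, and let $\tilde g_k$ be the product of the corresponding copies of the isotopy. In each small cube its Hamiltonian is a translate of $k^{-2}H_t(kx)$, so the assertions about convergence hold. On the other hand,
$$\varphi(\tilde g_k)=a\mathcal M(g)+bk^{-2}\Cal g\to a\mathcal M(g)\ne0.$$

If $M$ is a surface, then $\pi_1(\Ham(M))$ is finite and $\varphi$ descends to $\Ham(M)$. For every fixed $K$, the maps $g_k^K$ tend to the identity in $C^\alpha$, while
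$$2D(\varphi)\liminf_{k\to\infty}{\rm cl}(g_k^K)\ge K|a\mathcal M(g)|.$$
Since $K$ is arbitrary, the last assertion follows.
\end{proof}

\end{document}
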